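# Delocalization of One-Dimensional Random Band Matrices by Dirichlet Forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be an $N\times N$ Gaussian block band matrix on a ring, with band width $W\ge N^{1/2+\mathfrak c}$. We give a short proof of the theorem of Yau and Yin that, in the bulk, (i) the local semicircle law is valid down to the scale $N^{-1+\varepsilon}$, and (ii) with overwhelming probability no entry of a unit eigenvector exceeds $N^{-1/2+\varepsilon}$. The proof uses only loops of length one and two, a single stopping time, and no spatial decay estimate. A final section derives (iii) quantum unique ergodicity and (iv) GUE statistics.

## 1. Introduction

Anderson predicted that disorder can trap a quantum particle. Proofs of this localization in all dimensions go back to [FS, AM], while extended states have been much harder to establish. Random band matrices, whose entries $H_{xy}$ vanish when $|x-y|$ is large compared with a band width $W$, are a standard model for the problem. In one dimension, the work [CMI, FM] led to the following picture of the bulk spectrum:

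1. if $W\ll\sqrt N$, eigenvectors are localized and eigenvalues have Poisson statistics;
2. if $W\gg\sqrt N$, eigenvectors are extended and eigenvalues have GUE statistics.

For the first regime see [Dr, FZ]. In the second, after results for wider bands such as [EKYY, BYY, DY], Yau and Yin [YY] reached $W\ge N^{1/2+\mathfrak c}$. General profiles and entry distributions were treated in [ER], and higher dimensions in [DYYY2, DYYY3]. Ghosal and Remy [GR] proved mean-square quantum unique ergodicity whenever $W^2/N\to\infty$.

The central object is the $2$-loop
$$T_{ab}=W^{-1}\operatorname{tr}(P_aGP_bG^*),$$
where $G$ is the resolvent and $P_a$ projects onto one of the $L=N/W$ blocks. Along the flow of [SW, DY] it satisfies $dT=TST\,dt$ up to errors that contain longer loops. In [YY] these errors are controlled by approximating loops of every length by sums over trees. That approach requires sum-zero properties, spatial tail estimates and an induction on scales.

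We argue differently. By Ward's identity the row sums of $T$ equal its column sums, so $\Lambda=\operatorname{diag}(T\mathbf 1)-T$ is a graph Laplacian. Once $\Lambda$ is normalized by a deterministic Dirichlet form, the linear part of its equation is dissipative. The noise has variance $(\max T_{ab}+R)/W$ per unit of logarithmic time, where $R$ measures the effective resistance of the graph of blocks. On the ring $R\asymp L$, and $L\ll W$ is exactly the condition $W\gg\sqrt N$. This controls $T$ in operator norm. One energy inequality, in the spirit of Nash [Na], then bounds its entries.

Several ingredients come from earlier work.

- The flow and its parametrization are those of [YY]. Shortening loops by Ward's identity is standard; see [CES, DYYY3].
- Lai and Yang [LY] closed the two-dimensional flow at loops of length two, using Schatten norms of resolvent blocks together with spatial decay profiles. They also exploit block unitary invariance. Our Lemma 6.1 follows their Schatten-norm viewpoint.
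- The closest precedent is the work [OA] on the Anderson model in $d\ge3$, as explained and developed by Yang and Yin [YaY, Section 1.2]. There the Laplacian given by Ward's identity, quadratic form bounds on its pseudoinverse, and the $\ell^2$ norms of the rows of the $2$-loop replace pointwise decay.

What we add is the dissipative equation for $\Lambda$ itself, the resistance bound on its noise, and the Lyapunov function (5.2). Together they cover the whole delocalized regime of [YY] in one pass.

Sections 2–5 prove delocalization and the local law. Beyond Itô calculus they use only two classical Gaussian inequalities, those of Meyer and of Hanson–Wright. Section 6 proves quantum unique ergodicity and universality. We obtain quantum diffusion in operator norm only. The entrywise rates of [YY, Theorem 2.4], which lead to quantum unique ergodicity there, are neither needed nor reproved.

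## 2. The model and main results

### 2.1. Band matrix model

Let $N=WL$ with $L\ge3$. Split $\{1,\dots,N\}$ into blocks $\mathcal I_a$, $a\in\mathbb Z_L$, of size $W$, with coordinate projections $P_a$. The Hermitian matrix $H$ has centered Gaussian entries, independent up to symmetry, real on the diagonal and circular complex elsewhere, with
$$\mathbb E|H_{xy}|^2=S_{ab}/W\quad(x\in\mathcal I_a,\ y\in\mathcal I_b),\qquad S_{ab}=\tfrac13\mathbf 1(|a-b|\le1).$$
Its eigenvalues and unit eigenvectors are $\lambda_k$ and $\psi_k$. Throughout, $W\ge N^{1/2+\mathfrak c}$ for a fixed $\mathfrak c>0$.

Put $\Delta=1-S$, and let $\Delta^{-1}$ be its inverse on $\mathbf 1^\perp$, extended by zero. The eigenvalues of $\Delta$ are $\frac23(1-\cos p)$, $p\in\frac{2\pi}L\mathbb Z_L$, so $(\Delta^{-1})_{aa}=(L^2-1)/(4L)$. Hence the following holds with $R=L$.

> **(A)** $S$ is symmetric, stochastic and irreducible, $S_{aa}\ge c_0$ for a constant $c_0>0$, and $\max\{1,(\Delta^{-1})_{aa}\}\le R\le N^{-2\mathfrak c}W$ for all $a$.

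Except in (2.8), we use nothing else about $S$.

**Notation.** For vectors, $|f|$ is the Euclidean norm, $|f|_p$ is the $\ell^p$ norm, $e_a$ is a coordinate vector and $D_f=\operatorname{diag}(f)$. Next to $N\times N$ matrices or vectors in $\mathbb C^N$, a vector $f\in\mathbb C^L$ stands for $\sum_af_aP_a$. For matrices, $\|M\|$ is the operator norm, $\|M\|_k$ is the Schatten norm, and $M_{[ab]}=P_aMP_b$.

An event holds with high probability (w.h.p.) if, for every $D>0$, its probability is at least $1-N^{-D}$ for large $N$. We write $X\prec X'$ if $|X|\le N^\delta X'$ w.h.p. for every $\delta>0$. If $|X|\le N^C$ and $X'\ge N^{-C}$, such a bound passes to moments.

### 2.2. Main results

Fix $\kappa,\tau>0$. Let $G(z)=(H-z)^{-1}$, and let $m_{sc}$ be the Stieltjes transform of the semicircle law.

**Theorem 2.1 (Delocalization).** For every $D>0$ and all large $N$,
$$\mathbb P\Big(\max_{k:\,|\lambda_k|\le2-\kappa}|\psi_k|_\infty^2\le N^{-1+\tau}\Big)\ge1-N^{-D}.$$

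**Theorem 2.2 (Local semicircle law).** Let $z=E+i\eta$ and $\ell=\min(\eta^{-1/2},L)$. Uniformly in $|E|\le2-\kappa$ and $N^{-1+\tau}\le\eta\le1$,
$$\max_{x,y}|G_{xy}(z)-m_{sc}(z)\delta_{xy}|\prec\frac1{\sqrt{W\ell\eta}},\qquad\max_a\Big|\frac1W\operatorname{tr}(P_aG(z))-m_{sc}(z)\Big|\prec\frac1{W\ell\eta}.$$

*Proof of Theorem 2.1.* Take $\eta=N^{-1+\tau/2}$ and an $\eta$-net of energies in $[-2+\kappa,2-\kappa]$. Since $W\ell\eta\ge\min(W/L,N\eta)$ is at least a positive power of $N$, Theorem 2.2 gives $\max_x|G_{xx}|\le2$ on the whole net w.h.p. If $E$ is a net point with $|\lambda_k-E|\le\eta$, then $|\psi_k(x)|^2\le2\eta\operatorname{Im}G_{xx}(E+i\eta)\le4\eta$. ∎

**Theorem 2.3 (Quantum unique ergodicity).** Let $\eta_\circ=N^{-1}(W/L)^{1/3}$ and $z_\circ=E+i\eta_\circ$. Uniformly in $|E|\le2-\kappa$ and in real $f\perp\mathbf 1$ with $|f|_1\le2$,
$$\Xi(f)^2:=\sum_{i,j}\frac{\eta_\circ^4\,|L\langle\psi_i,f\psi_j\rangle|^2}{|\lambda_i-z_\circ|^2|\lambda_j-z_\circ|^2}\quad\text{satisfies}\quad\mathbb E\,\Xi(f)^2\prec(L/W)^{1/3}\le N^{-2\mathfrak c/3}.$$

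By Markov's inequality, with probability at least $1-N^{-\mathfrak c/4}$ we have $|L\langle\psi_i,f\psi_j\rangle|\le N^{-\mathfrak c/6}$ for all $\lambda_i,\lambda_j$ within $\eta_\circ$ of $E$. Taking $f=|\mathcal A|^{-1}\mathbf 1_{\mathcal A}-L^{-1}\mathbf 1$ for $\mathcal A\subset\mathbb Z_L$ gives both assertions of [YY, Theorem 2.5].

**Theorem 2.4 (Bulk universality).** Let $p^{(k)}$ be the $k$-point marginal of the joint density of the unordered eigenvalues. For $|E|\le2-\kappa$, fixed $k$ and $\mathcal O\in C_c^\infty(\mathbb R^k)$,
$$\lim_{N\to\infty}\int\mathcal O(\boldsymbol\alpha)\,\big(p_H^{(k)}-p_{\rm GUE}^{(k)}\big)(E+\boldsymbol\alpha/N)\,d\boldsymbol\alpha=0.$$

### 2.3. Stochastic flow and propagator

For each unordered pair $\{c,d\}$, allowing $c=d$, choose a Hilbert–Schmidt orthonormal basis of the Hermitian matrices supported on the blocks $(c,d)$ and $(d,c)$. Multiply it by $\sqrt{S_{cd}/W}$, and call the resulting matrices $K_\alpha$. Then
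$$\sum_\alpha K_\alpha MK_\alpha=\frac1W\sum_{c,d}S_{cd}\operatorname{tr}(P_dM)P_c,\qquad\sum_\alpha|\operatorname{tr}K_\alpha M|^2=\frac1W\sum_{c,d}S_{cd}\|M_{[cd]}\|_2^2.\tag{2.1}$$
Both identities also hold for each pair $\{c,d\}$ separately.

Let $H_t=\sum_\alpha B_\alpha(t)K_\alpha$, with independent real Brownian motions $B_\alpha$. It has the law of $\sqrt t\,H$. Fix $m$ with $|m|=1$ and $\operatorname{Im}m\ge c>0$, and set
$$z_t=-m^{-1}-tm,\qquad\sigma=1-t,\qquad\eta=\operatorname{Im}z_t=\sigma\operatorname{Im}m,\qquad G=G_t=(H_t-z_t)^{-1}.$$
Thus $G_0=m$ and $\eta\asymp\sigma$. We usually omit the subscript $t$. Define
$$g_a=\frac{\operatorname{tr}P_aG}W,\qquad T_{ab}=\frac{\|G_{[ab]}\|_2^2}W,\qquad\mu=\max_a|g_a-m|,\qquad q=\max_{a,b}T_{ab}.$$
Ward's identity $GG^*=G^*G=\eta^{-1}\operatorname{Im}G$ gives
$$T\mathbf 1=T^{\mathsf T}\mathbf 1=\rho:=\eta^{-1}\operatorname{Im}g,\qquad|\sigma\rho_a-1|\le C\mu,\tag{2.2}$$
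$$\|GP_a\|_2^2=W\rho_a,\qquad\|GP_a\|^2\le\|GP_a\|_4^2=\eta^{-1}\|(\operatorname{Im}G)_{[aa]}\|_2\le\eta^{-1}\sqrt{Wq}.\tag{2.3}$$
The same relations hold for $G^*$.

The propagator $\Theta=(1-tS)^{-1}=(\sigma+t\Delta)^{-1}$ solves $\partial_t\Theta=\Theta S\Theta$. Its entries are nonnegative and increase with $t$. Put $\theta_t=\max_{a,b}\Theta_{ab}\ge1$. Our reference Dirichlet form is
$$\Omega=\sigma^{-1}\Delta\Theta,\qquad|f|_\Omega^2=\langle f,\Omega f\rangle.$$
All these matrices are functions of $\Delta$, and $0\le\Delta\le2$. Checking on eigenvalues gives
$$\Omega=\sigma^{-1}-S\Theta,\qquad t\Omega=\sigma^{-1}-\Theta,\qquad\partial_t\Omega=(\sigma^{-1}+S\Theta)\Omega,\tag{2.4}$$
$$\frac\Delta{2\sigma}\le\Omega\le\frac2\sigma,\qquad\Omega^{-1}=t\sigma+\sigma^2\Delta^{-1}\ \text{ on }\mathbf 1^\perp,\tag{2.5}$$
$$0\le\Theta\le3(\sigma+\Delta)^{-1}.\tag{2.6}$$
The entries of a positive semidefinite matrix are bounded by its largest diagonal entry. Separating the constant mode in (2.6) therefore yields
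$$|\Theta_{ab}-(L\sigma)^{-1}|\le3R.\tag{2.7}$$
On the ring, summing (2.6) over Fourier modes also yields
$$\theta_t\le C\big((L\sigma)^{-1}+\sigma^{-1/2}\big).\tag{2.8}$$

### 2.4. Estimates on loops

**Theorem 2.5.** Assume (A), and let $0\le t_*\le1-N^{-1+\tau}$. At time $t_*$, uniformly in $m$ and $t_*$,
$$q\prec\theta_{t_*},\qquad\mu\prec\theta_{t_*}/W,\qquad\sigma\|T-\Theta\|\le N^{-c}\ \text{ w.h.p.},$$
where $c>0$ depends on $\mathfrak c$ and $\tau$.

*Proof of Theorem 2.2.* Choose $t_*=|m_{sc}(z)|^2$ and $m=m_{sc}(z)/\sqrt{t_*}$. From $z=-m_{sc}^{-1}-m_{sc}$ we get $z_{t_*}=\sqrt{t_*}\,z$, so $G(z)$ has the law of $\sqrt{t_*}\,G_{t_*}$. In the bulk $\operatorname{Im}m_{sc}\ge c$. Hence $t_*\ge c$, $\operatorname{Im}m\ge c$ and $1-t_*\asymp\operatorname{Im}z$. By (2.8), $\theta_{t_*}\le C/(\ell\operatorname{Im}z)$, and Theorem 2.5 gives the averaged law.

The law of $G$ is unchanged by conjugation with $\bigoplus_aU_a$, where the $U_a$ are Haar unitaries, independent of each other and of $G$. Let $u$ and $u'$ be columns of $U_a$ and $U_b$, viewed in $\mathbb C^N$. Conditionally on $G$,
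$$\langle u,Gu'\rangle-g_a\langle u,u'\rangle\prec W^{-1}\|G_{[ab]}\|_2\le\sqrt{q/W}.$$
If $a\ne b$ or $u=u'$, this is the Hanson–Wright inequality, since a uniform unit vector is a normalized Gaussian vector. For distinct columns of one block it follows by polarization, since each $(u+i^ku')/\sqrt2$ is uniform. The bounds on $q$ and $\mu$ now give the entrywise law. ∎

Under (A) alone, (2.7) gives the same result with $(W\ell\eta)^{-1}$ replaced by $R/W+(N\eta)^{-1}$. So Theorem 2.1 holds for every profile satisfying (A). This includes the nearest-neighbor block models on tori of dimension $d\ge2$ with blocks of size at least $N^c$, treated in [DYYY2, DYYY3], for which one may take $R=C\log N$.

### 2.5. Strategy of the proof of Theorem 2.5

By (2.2), the matrix $\Lambda=D_\rho-T$ has zero row and column sums. On $\mathbf 1^\perp$ define
$$Y=\Omega^{-1/2}\Lambda\,\Omega^{-1/2}-t.$$
By (2.4), $T-\Theta=D_\rho-\sigma^{-1}-\Omega^{1/2}Y\Omega^{1/2}$. Hence
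$$\sigma\|T-\Theta\|\le C\mu+2\|Y\|.\tag{2.9}$$

Write $\theta=\theta_{t_*}$ and $\varepsilon=N^{-\delta}$, where $0<\delta<\min(\mathfrak c,\tau)/5$ is arbitrary. By (A) and (2.7), $\theta+R\le\varepsilon^5W$ for large $N$. This is the only use of the assumption on the band width. Let $\hat t$ be the first time at which one of
$$\mu<\varepsilon^2,\qquad\|Y\|<\varepsilon,\qquad q<\theta/\varepsilon\tag{2.10}$$
fails, with $\hat t=t_*$ if none fails before $t_*$. Initially $\mu=0$, $Y=0$ and $q=1$. For $t\le\hat t$ we have
$$(q+R)/W\le2\varepsilon^4,\qquad\rho_a\le2/\sigma,\qquad\sigma\|T-\Theta\|\le3\varepsilon.\tag{2.11}$$

**Steps 1, 2 and 3** show that the three strict inequalities in (2.10) still hold w.h.p. at time $\hat t$. By continuity, $\hat t=t_*$. Integration in time costs only $\int_0^{t_*}dt/\sigma\le\log N$.

## 3. Properties of $T$ and $\Lambda$

Test vectors $f,h$ are real from now on. Put $\gamma=S(g-m)$, so that $|\gamma|_\infty\le\mu$. Itô's formula and (2.1) give
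$$dG=G(\gamma\,dt-dH_t)G.\tag{3.1}$$

### 3.1. Dynamics of $T$

We have $\langle f,Th\rangle=W^{-1}\operatorname{tr}(fGhG^*)$. For an $N\times N$ matrix $K$, define the real $L\times L$ matrix $\mathcal R[K]$ by
$$\langle f,\mathcal R[K]h\rangle=\frac2W\operatorname{Re}\operatorname{tr}(KGhG^*fG),\qquad\mathcal R_\alpha=\mathcal R[K_\alpha].$$
By (2.1), the covariation of $G$ and $G^*$ contributes $TST$, and so
$$dT=(TST+\mathcal R[\gamma])\,dt-\sum_\alpha\mathcal R_\alpha\,dB_\alpha.\tag{3.2}$$
Transposing $T$ or $\mathcal R[K]$ amounts to replacing $G$ and $K$ by their adjoints. Each estimate below therefore has a transposed version with the same proof.

**Lemma 3.1.** For all $a,b,h$,
$$|\mathcal R[\gamma]_{ab}|\le\frac{2\mu q}\eta,\qquad\sum_\alpha(\mathcal R_\alpha)_{ab}^2\le\frac{4q^2}\eta\sqrt{\frac qW},\qquad\sum_\alpha|\mathcal R_\alpha h|^2\le\frac{4q}{W^2}\|GhG^*\|_2^2.$$
For $h=e_b$, the last bound is at most $4q^2/(W\eta^2)$.

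*Proof.* Hölder's inequality gives $|\mathcal R[\gamma]_{ab}|\le2W^{-1}\mu\|P_aG\|_4\|GP_b\|_4\|G_{[ab]}\|_2$, and (2.3) gives the first bound. By (2.1) and $\|G_{[ad]}\|^2\le Wq$,
$$\sum_\alpha\langle e_a,\mathcal R_\alpha h\rangle^2\le\frac4{W^3}\sum_{c,d}S_{cd}\|P_cGhG^*G_{[ad]}\|_2^2\le\frac{4q}{W^2}\|GhG^*P_a\|_2^2.$$
For the second bound, take $h=e_b$ and use $\|GP_bG^*P_a\|_2^2\le\|GP_b\|^2\,Wq$ with (2.3). For the third, sum over $a$. The last assertion follows from $\|GP_bG^*\|_2=\|GP_b\|_4^2$. ∎

### 3.2. Ward's identity and the dynamics of $\Lambda$

Let $Q=(2i\eta)^{-1}-G^*$. Ward's identity says that $GQ=QG=G^*/(2i\eta)$. Since $G^{-1}G^*$ is unitary, $\|Q\|=1/(2\eta)$. Define
$$\langle f,\mathcal N[K]h\rangle=\frac2W\operatorname{Re}\operatorname{tr}(KGhQfG),\qquad\mathcal N_\alpha=\mathcal N[K_\alpha].$$
Then
$$\langle f,\mathcal N[K]\mathbf 1\rangle=\frac{\operatorname{Im}\operatorname{tr}(KG^*fG)}{W\eta},\qquad\langle\mathbf 1,\mathcal N[K]h\rangle=\frac{\operatorname{Im}\operatorname{tr}(KGhG^*)}{W\eta}.\tag{3.3}$$
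Both vanish for Hermitian $K$. So each $\mathcal N_\alpha$ has zero row and column sums, and we set $Y_\alpha=\Omega^{-1/2}\mathcal N_\alpha\Omega^{-1/2}$ on $\mathbf 1^\perp$.

**Lemma 3.2.** We have
$$dY=\Big(-\tfrac12(\Omega Y+Y\Omega)-YS\Omega Y+\mathcal E\Big)dt-\sum_\alpha Y_\alpha\,dB_\alpha,\tag{3.4}$$
where, whenever $\|Y\|\le1$ and $\max_a\rho_a\le2/\sigma$,
$$\|\mathcal E\|\le\frac{C\mu}\sigma,\qquad\Big\|\sum_\alpha Y_\alpha^{\mathsf T}Y_\alpha\Big\|+\Big\|\sum_\alpha Y_\alpha Y_\alpha^{\mathsf T}\Big\|\le\frac C\sigma\cdot\frac{q+R}W.\tag{3.5}$$

*Proof.* **The equation.** From (3.1), (3.2) and $\partial_t\eta^{-1}=(\sigma\eta)^{-1}$,
$$d\Lambda=\big(\sigma^{-1}D_\rho-TST+\mathcal N[\gamma]\big)dt-\sum_\alpha\mathcal N_\alpha\,dB_\alpha.$$
We recenter the test vectors at the block where $\gamma$ acts, by defining
$$\langle f,\mathcal N^\circ h\rangle=\sum_c\big\langle f-f_c\mathbf 1,\ \mathcal N[\gamma_cP_c]\,(h-h_c\mathbf 1)\big\rangle.$$
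Let $w=\eta^{-1}\operatorname{Im}\gamma=S\rho-\sigma^{-1}\mathbf 1$. For $K=\gamma_cP_c$, the two quantities in (3.3) equal $w_c(T^{\mathsf T}f)_c$ and $w_c(Th)_c$. Expanding the definition of $\mathcal N^\circ$ gives
$$\mathcal N[\gamma]=\mathcal N^\circ+TD_w+D_wT-D_wD_\rho.$$
Substitute $T=D_\rho-\Lambda$ and put $A=D_{S\rho}-SD_\rho$. The drift of $\Lambda$ becomes
$$D_\rho A+2\sigma^{-1}\Lambda-\Lambda A-A^{\mathsf T}\Lambda-\Lambda S\Lambda+\mathcal N^\circ.$$
With $A'=A-\sigma^{-1}\Delta$, this equals $\sigma^{-2}-(\sigma^{-1}-\Lambda)S(\sigma^{-1}-\Lambda)+F$, where
$$F=(D_\rho A-\sigma^{-2}\Delta)-\Lambda A'-A'^{\mathsf T}\Lambda+\mathcal N^\circ.$$
Let $X=\Lambda-t\Omega$. By (2.4), $\sigma^{-1}-\Lambda=\Theta-X$ and $\partial_t(t\Omega)=\sigma^{-2}-\Theta S\Theta$. Hence $X$ has drift
$$\Theta SX+XS\Theta-XSX+F.$$
Now $Y=\Omega^{-1/2}X\Omega^{-1/2}$, and $S\Theta-\frac12\Omega^{-1}\partial_t\Omega=-\frac12\Omega$ by (2.4). This proves (3.4) with $\mathcal E=\Omega^{-1/2}F\Omega^{-1/2}$.

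**The drift.** By (2.2), $\langle f,\Lambda f\rangle=\frac12\sum_{a,b}T_{ab}(f_a-f_b)^2$. Since $\Lambda=\Omega^{1/2}(t+Y)\Omega^{1/2}$, the bound $\|Y\|\le1$ and (2.5) imply
$$\sum_{a,b}\big(T_{ab}+\sigma^{-1}S_{ab}\big)(f_a-f_b)^2+\sigma|\Lambda f|^2+\sigma|\Lambda^{\mathsf T}f|^2\le C|f|_\Omega^2.\tag{3.6}$$
The terms of $F$ satisfy
$$\langle f,(D_\rho A-\sigma^{-2}\Delta)h\rangle=\frac12\sum_{c,d}S_{cd}(\rho_c\rho_d-\sigma^{-2})(f_c-f_d)(h_c-h_d),$$
$$(A'h)_c=\sum_dS_{cd}(\rho_d-\sigma^{-1})(h_c-h_d),$$
$$|\langle f,\mathcal N^\circ h\rangle|\le\frac\mu\eta\sum_c\Big(\sum_bT_{cb}(h_b-h_c)^2\Big)^{1/2}\Big(\sum_aT_{ac}(f_a-f_c)^2\Big)^{1/2}.$$
The last line uses $\|Q\|=1/(2\eta)$ and Hilbert–Schmidt norms for the two outer factors. By (2.2), (3.6) and Cauchy–Schwarz, we get first $|A'h|\le C\mu\sigma^{-1/2}|h|_\Omega$ and then $|\langle f,Fh\rangle|\le C\mu\sigma^{-1}|f|_\Omega|h|_\Omega$. This is the bound on $\mathcal E$.

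**The noise.** Let $\mathcal V$ be the family of $2L$ vectors $\sqrt\sigma\,e_a$ and $\sigma\Delta^{-1/2}e_a$. By (2.5), $\langle v,\Omega^{-1}v\rangle\le\sum_{f\in\mathcal V}\langle f,v\rangle^2$ for $v\perp\mathbf 1$. For any $N\times N$ matrix $M$,
$$\begin{aligned}\sum_{f\in\mathcal V}\|MfGP_d\|_2^2&\le\sigma\sum_a\|MP_a\|_2^2\,Wq+\sigma^2\|M\|_2^2\sum_b(\Delta^{-1})_{bb}\,WT_{bd}\\&\le\sigma W(q+2R)\|M\|_2^2.\end{aligned}\tag{3.7}$$
Since $\mathcal N_\alpha\mathbf 1=0$, for $\alpha$ belonging to the pair $\{c,d\}$ we may replace $h$ by $h^{cd}=h-\frac12(h_c+h_d)\mathbf 1$. Apply (2.1) pair by pair, and then (3.7) with $M=P_cGh^{cd}Q$:
$$\begin{aligned}\sum_\alpha|\Omega^{-1/2}\mathcal N_\alpha h|^2&\le\frac4{W^3}\sum_{c,d}S_{cd}\sum_{f\in\mathcal V}\|P_cGh^{cd}QfGP_d\|_2^2\\&\le\frac{\sigma(q+2R)}{W\eta^2}\sum_{b,c,d}S_{cd}T_{cb}\,(h^{cd}_b)^2.\end{aligned}$$
We have $(h_b^{cd})^2\le2(h_b-h_c)^2+(h_c-h_d)^2$ and $\sum_bT_{cb}\le2/\sigma$. So the last sum is at most $C|h|_\Omega^2$ by (3.6). This bounds $\sum_\alpha Y_\alpha^{\mathsf T}Y_\alpha$. Replacing $G,Q$ by their adjoints bounds $\sum_\alpha Y_\alpha Y_\alpha^{\mathsf T}$. ∎

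## 4. The $1$-loop estimate

For a Lipschitz map $v:\mathbb R^n\to\mathbb C^n$ and a standard Gaussian vector $\xi$, write $\partial^*v=\sum_\alpha(\xi_\alpha v_\alpha-\partial_\alpha v_\alpha)$. This variable has mean zero. Meyer's inequality [Nu, Proposition 1.5.4] states that, for $1<p<\infty$,
$$\mathbb E|\partial^*v|^p\le C_p\,\mathbb E\big(|v|+\|\nabla v\|_2\big)^p,\tag{4.1}$$
with $C_p$ independent of $n$.

**Lemma 4.1.** For every $\delta>0$, w.h.p. we have $\mu\le N^\delta(1+q)/W+C\mu^2$ for all $t\le t_*$.

*Proof.* Fix $t$ and $a$, and write $H_t=\sqrt t\sum_\alpha\xi_\alpha K_\alpha$. Put
$$u_\alpha=\sqrt t\,W^{-1}\operatorname{tr}(P_aK_\alpha G).$$
This vanishes unless the pair of $\alpha$ contains $a$. We condition on all other variables, so that $\nabla$ and $\partial^*$ involve only such $\alpha$. From $H_tG=1+z_tG$ and (2.1),
$$Z_a:=1+z_tg_a+t\,g_a(Sg)_a=\partial^*u.\tag{4.2}$$
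For these $\alpha$, the first identity in (2.1) and $\sum_dS_{ad}=1$ give $\sum_\alpha\|\partial_\alpha G_{[bc]}\|_2^2\le2Wq^2$ for all $b,c$. With the second identity in (2.1), we obtain almost everywhere
$$|u|^2\le q/W^2,\qquad\|\nabla u\|_2^2\le2q^2/W^2,\qquad|\nabla q|^2\le8q^3.\tag{4.3}$$
Hence $v=u/(1+q)$ satisfies the deterministic bound $|v|+\|\nabla v\|_2\le C/W$. Moreover
$$\frac{Z_a}{1+q}=\partial^*v-\frac{u\cdot\nabla q}{(1+q)^2}=\partial^*v+O(W^{-1}).$$
By (4.1), $Z_a\prec(1+q)/W$. A polynomial net makes this simultaneous in $t$, because $\|G\|\le N$ and $H_t$ is w.h.p. $\frac13$-Hölder with constant $N^C$.

With $r=g-m$, the definition of $z_t$ gives
$$Z_a=-m^{-1}\big((1-tm^2S)r\big)_a+t\,r_a(Sr)_a.$$
It remains to show that
$$|(1-tm^2S)r|_\infty\ge c|r|_\infty\qquad\text{for all }r\in\mathbb C^L.\tag{4.4}$$
The matrix $S-c_0$ has nonnegative entries and row sums $1-c_0$. Also $|1-c_0tm^2|^2=(1-c_0t)^2+4c_0t(\operatorname{Im}m)^2$. So (4.4) holds with the constant
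$$|1-c_0tm^2|-(1-c_0)t\ \ge\ 1-t+c_0t(\operatorname{Im}m)^2\ \ge\ c.\qquad∎$$

## 5. Analysis of the flow

### 5.1. Proof of Theorem 2.5, step 1

By Lemma 4.1 and (2.11), w.h.p. $\mu\le2\varepsilon^3+C\varepsilon^4<\varepsilon^2$ at time $\hat t$.

### 5.2. Proof of Theorem 2.5, step 2

We use a trace-exponential potential, as is usual in matrix concentration [Tr]. Let
$$\mathbf Y=\varepsilon^{-2}\begin{pmatrix}0&Y\\Y^{\mathsf T}&0\end{pmatrix},\qquad\Psi=\operatorname{tr}\cosh\mathbf Y.$$
Work in an eigenbasis of $\mathbf Y$, with eigenvalues $y_i$. By convexity of $\cosh$, the second derivative of $\Psi$ in a real symmetric direction $M$ is
$$\sum_{i,j}M_{ij}^2\,\frac{\sinh y_i-\sinh y_j}{y_i-y_j}\le\sum_{i,j}M_{ij}^2\,\frac{\cosh y_i+\cosh y_j}2=\operatorname{tr}(M^2\cosh\mathbf Y).$$
For $t\le\hat t$, Lemma 3.2 and (2.11) bound the three parts of the drift of $\Psi$.

- The linear term contributes $-\operatorname{tr}\big((\Omega\oplus\Omega)\,\mathbf Y\sinh\mathbf Y\big)\le0$.
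- Since $\|YS\Omega Y\|+\|\mathcal E\|\le C\varepsilon^2/\sigma$, the other first-order terms contribute at most $C\Psi/\sigma$.
- The Itô correction is at most $C\varepsilon^{-4}\frac{q+R}{W\sigma}\Psi\le C\Psi/\sigma$.

Thus $\sigma^C\Psi$, stopped at $\hat t$, is a supermartingale. It starts below $2L$, so $\mathbb E\Psi_{\hat t}\le N^{C'}$. If $\|Y\|\ge\varepsilon$, then $\Psi\ge\cosh(1/\varepsilon)$. By Markov's inequality, $\|Y_{\hat t}\|<\varepsilon$ w.h.p.

### 5.3. Proof of Theorem 2.5, step 3

Fix $f,h$ with $|f|_1,|h|_1\le2$. Put $\mathbf x=T^{\mathsf T}f$ and $\mathbf y=Th$. When $\max_a\rho_a\le2/\sigma$,
$$|\mathbf x|_1+|\mathbf y|_1\le8/\sigma.\tag{5.1}$$
Consider
$$\Phi=\langle f,Th\rangle+\sigma\big(|\mathbf x|^2+|\mathbf y|^2\big).\tag{5.2}$$
Its derivative with respect to $T$ is
$$\phi(M)=\langle f,Mh\rangle+2\sigma\langle f,M\mathbf x\rangle+2\sigma\langle\mathbf y,Mh\rangle.$$
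By (5.1), this is a linear combination of entries of $M$ whose coefficients have bounded $\ell^1$ norm.

The term $TST$ in (3.2) and the derivative of $\sigma$ contribute the drift
$$\langle\mathbf x,S\mathbf y\rangle-|\mathbf x|^2-|\mathbf y|^2+2\sigma\langle\mathbf x,T^{\mathsf T}S\mathbf x\rangle+2\sigma\langle\mathbf y,TS\mathbf y\rangle.$$
Half of $-|\mathbf x|^2-|\mathbf y|^2$ absorbs $\langle\mathbf x,S\mathbf y\rangle$. When $\sigma\|T-\Theta\|\le\frac14$, the other half absorbs the cost of replacing $T$ by $\Theta$. The full drift of $\Phi$ is then at most
$$2\sigma\langle\mathbf x,\Theta S\mathbf x\rangle+2\sigma\langle\mathbf y,\Theta S\mathbf y\rangle+\phi(\mathcal R[\gamma])+\sigma\sum_\alpha\big(|\mathcal R_\alpha^{\mathsf T}f|^2+|\mathcal R_\alpha h|^2\big).\tag{5.3}$$

Take $f=e_a$, $h=e_b$ and $t\le\hat t$. The entries of $\Theta S$ lie in $[0,\theta]$. By (5.1) and Lemma 3.1, the expression (5.3) is at most
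$$C\sigma^{-1}(\theta+\mu q+q^2/W)\le C\theta/\sigma.$$
By Minkowski's inequality and Lemma 3.1, the quadratic variation of $\Phi$ grows at the rate
$$\sum_\alpha\phi(\mathcal R_\alpha)^2\le C\sigma^{-1}q^2\sqrt{q/W}\le C\theta^2/\sigma.$$
Since $\Phi_0\le3$, the exponential martingale inequality gives $T_{ab}\le\Phi\le\theta\log^2N<\theta/\varepsilon$ at time $\hat t$, w.h.p. A union bound over $a,b$ completes Step 3.

We conclude that w.h.p. $\hat t=t_*$ and (2.10) holds there. Since $\delta$ is arbitrarily small, $q\prec\theta$. Lemma 4.1 then gives $\mu\prec\theta/W$, and (2.11) gives the bound on $T-\Theta$. This proves Theorem 2.5, and with it Theorems 2.1 and 2.2. ∎

## 6. Auxiliary proofs for quantum unique ergodicity and universality

### 6.1. Two further loop estimates

**Lemma 6.1.** In the setting of Theorem 2.5, $\max_{a,b}\|G_{[ab]}\|\prec\theta$ at time $t_*$.

*Proof.* Fix an even $n\ge4$. Put $\bar q=\theta/\varepsilon$, $\beta=\theta/\varepsilon^2$ and $b_k=\bar q\beta^{k-2}$. Stop the flow at $\hat t$, or earlier if one of the quantities
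$$V_{ab}=W^{-1}\|G_{[ab]}\|_n^n=W^{-1}\operatorname{tr}(P_aGP_bG^*)^{n/2}$$
reaches $b_n$. Until then, interpolation gives $W^{-1}\|G_{[cd]}\|_k^k\le b_k$ for $2\le k\le n$. By Hölder's inequality, every $k$-loop $W^{-1}\operatorname{tr}\prod_{i\le k}P_{a_i}G_i$ with $G_i\in\{G,G^*\}$ is bounded by $b_k$. Ward's identity gives
$$\|P_cG_1MG_2P_d\|_k\le\|M\|\,\|P_cG_1\|_{2k}\|G_2P_d\|_{2k}\le\eta^{-1}\|M\|\max_e\|G_{[ee]}\|_k.$$
So a $(k+1)$-loop in which one projection is replaced by $M$ is bounded by $\|M\|b_k/\eta$.

The drift of $V_{ab}$ has two kinds of terms. Those containing $\gamma$ are bounded by $\mu b_n/\eta$. By (2.1), each covariation term joins a $k$-loop to an $(n+2-k)$-loop through $S$. We may assume $2\le k\le n/2+1\le n-1$. The term is then the longer loop with one projection replaced by a matrix of norm at most $b_k$. It is bounded by $b_kb_{n+1-k}/\eta=\varepsilon b_n/\eta$.

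Each of the $n$ martingale terms has coefficients $W^{-1}\operatorname{tr}(K_\alpha G_1P_cMP_dG_1)$, where $M$ is a product of $n-1$ blocks. By (2.1) and (2.3), their squared moduli sum to at most
$$W^{-3}\|G_1P_c\|^2\|M\|_2^2\max_{e,e'}\|G_{[ee']}\|^2\le\frac{\sqrt{Wq}}{W^3\eta}\max_{e,e'}\|G_{[ee']}\|_n^{2n}\le\frac{C\varepsilon^2b_n^2}\sigma.$$
Initially $V_{ab}\le1$. Hence w.h.p. $V_{ab}\le1+\varepsilon b_n\log^2N<b_n$ at the stopping time, which therefore equals $t_*$. Thus $\|G_{[ab]}\|\le W^{1/n}N^{2\delta}\theta$. Take $n$ large and $\delta$ small. ∎

**Lemma 6.2.** Let $T^+_{ab}=W^{-1}\operatorname{tr}(P_aGP_bG)$. At time $t_*$, $\mathbb ET^+_{ab}\prec1+\theta^3/W^2$.

*Proof.* Identity (4.2) remains valid for the resolvent $(H_t-z_t-sP_b)^{-1}$, with $z_t+s\delta_{ab}$ in place of $z_t$. Differentiating at $s=0$ gives
$$\partial^*u'=m\delta_{ab}-m^{-1}\big((1-tm^2S)T^+\big)_{ab}+O\big(\mu+\mu\max_{c,d}|T^+_{cd}|\big).\tag{6.1}$$
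Here $u'$ is obtained from $u$ by replacing each block $G_{[da]}$ by $G_{[db]}G_{[ba]}$. The computation of (4.3) and Lemma 6.1 give
$$|u'|+\|\nabla u'\|_2\le C\,\frac{1+q}W\max_{c,d}\|G_{[cd]}\|\prec\frac{\theta^2}W.$$
By (4.1) and (4.4), $\max|T^+_{cd}|\prec1+\theta^2/W$. Insert this into the error term of (6.1), take expectations, and use $\mathbb E\partial^*u'=0$ and (4.4). ∎

### 6.2. Proof of Theorem 2.3

We use only (A) with $R=L$. Choose $m,t_*$ for $z_\circ$ as in Section 2.4, and put
$$J_t=W^{-1}\operatorname{tr}(f\operatorname{Im}G\,f\operatorname{Im}G)=\frac{\eta^2}W\|GfG^*\|_2^2=\frac12\langle f,Tf\rangle-\frac12\operatorname{Re}\langle f,T^+f\rangle.\tag{6.2}$$
Since $\mathbb E\,\Xi(f)^2=t_*(N\eta_\circ)^2W^{-1}\mathbb EJ_{t_*}$, it suffices to prove $\mathbb EJ_{t_*}\prec R$.

Theorem 2.5 and Lemmas 6.1–6.2 apply at every $t\le t_*$, with $\theta_t$ in place of $\theta$. Together with (2.7) and the choice of $\eta_\circ$, they give
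$$\theta_t^3\le CRW^2,\qquad\mu^2\theta_t\prec R,\qquad J_t\le4q\prec\theta_t,\qquad\mathbb ET^+_{ab}\prec R.\tag{6.3}$$
Let $\sigma_0=(LR\log N)^{-1}$ and $t_0=1-\sigma_0$, so that $\theta_{t_0}\prec R$. If $t_*\le t_0$ we are done. Otherwise take $h=f$ in (5.2). Then $\Phi_{t_0}\prec R$, and we bound the terms of (5.3) for $t_0\le t\le t_*$. Recall that $\theta_t\ge(L\sigma)^{-1}$, since $\Theta$ has row sums $1/\sigma$.

*The $\Theta$ terms.* Since $f\perp\mathbf 1$, we have $\langle\mathbf 1,\mathbf x\rangle=\langle\mathbf 1,\mathbf y\rangle=\langle\rho,f\rangle=O(\mu/\sigma)$. By (2.7) and (5.1), these terms are w.h.p. at most $C(\mu^2\theta_t+R)/\sigma\prec R/\sigma$.

*The Itô correction.* By Lemma 3.1, (6.2) and (6.3), it is at most $CqJ_t/(W\sigma)\prec\sqrt{RJ_t}/\sigma$.

*The $\gamma$ term.* Let $G'=(H_t-z_t-i\sigma_0)^{-1}$. Since $t=1-o(1)$, this is, up to scaling and in law, a resolvent of $H$ at a bulk point of height comparable to $\sigma_0$. Hence $\|G'_{[bc]}\|_2^2\prec WR$ and $\|G'_{[bc]}\|\prec R$. Ward's identity and Lemma 6.1 give $\|G'^*P_c\|^2\prec R/\sigma_0$ and $\|GP_b\|^2\prec\theta_t/\sigma$. Using $G^*=G'^*+i\sigma_0G^*G'^*$ and $R\sigma_0\le\sigma\theta_t$, we find
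$$\|GfG^*P_c\|_2\le\sum_b|f_b|\,\|GP_b\|\,\|G'_{[cb]}\|_2+\sigma_0\|GfG^*\|_2\|G'^*P_c\|\prec\sqrt{\frac{W\theta_t(R+J_t)}\sigma}.$$
Therefore
$$|(\mathcal R[\gamma]f)_c|\le\frac{2\mu}W\|GfG^*P_c\|_2\|P_cG\|_2\prec\frac{\sqrt{R(R+J_t)}}\sigma.$$
The same bound holds for $\mathcal R[\gamma]^{\mathsf T}f$, and hence for $\phi(\mathcal R[\gamma])$ by (5.1).

Let $\bar J=\sup_{t_0\le t\le t_*}\mathbb EJ_t$. Integrating the expected drift gives $\mathbb E\langle f,Tf\rangle\le\mathbb E\Phi\le N^\delta(R+\sqrt{R\bar J})$ for every $\delta>0$. By (6.2) and (6.3), $\bar J\prec R+\sqrt{R\bar J}$, and so $\bar J\prec R$. ∎

### 6.3. Proof of Theorem 2.4

We follow the comparison scheme of [XYYY], which is also used in [YY]. Fix a small $\tau>0$, and let
$$H^\zeta=\sqrt{1-\zeta}\,H+\sqrt\zeta\,H_{\rm GUE},\qquad0\le\zeta\le\zeta_*=N^{-1+\tau},$$
with an independent GUE matrix of entry variance $1/N$. The profile $(1-\zeta)S+\zeta\mathbf 1\mathbf 1^{\mathsf T}/L$ satisfies (A) with $R=L$, because its Laplacian is at least $(1-\zeta)\Delta$. So the local law and Theorem 2.3 hold uniformly in $\zeta$. The block traces $g_a(z)$ of its resolvent satisfy $|\partial_\eta g_a|\le|g_a|/\eta$. Hence, at bulk energies,
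$$g_a(E'+i\eta)\prec1+(N\eta)^{-1}.\tag{6.4}$$

*Step 1: universality of $H^{\zeta_*}$.* We use the following case of [LSY, Theorem 2.2], in its Hermitian version. Let $V$ be deterministic with $\|V\|\le N^C$. Suppose that $m_V(z)=N^{-1}\operatorname{tr}(V-z)^{-1}$ satisfies $c\le\operatorname{Im}m_V\le C$ for $|\operatorname{Re}z-E|\le N^{-1/4}$ and $N^{-1+\tau/2}\le\operatorname{Im}z\le10$. Then the correlation functions of $V+\sqrt{\zeta_*}H_{\rm GUE}$ at $E$, rescaled by the free convolution density, converge weakly to those of the GUE, uniformly in such $V$.

By the local law, $V=\sqrt{1-\zeta_*}\,H$ satisfies these hypotheses w.h.p. The density in question is $\pi^{-1}\operatorname{Im}s$, where $s$ is the unique solution of $s=m_V(E+\zeta_*s)$ in the upper half-plane. The local law and Rouché's theorem give $s=m_{sc}(E)+o(1)$. So Theorem 2.4 holds for $H^{\zeta_*}$.

*Step 2: smoothing.* For bounded $\boldsymbol\alpha$, let $z_j=E+\alpha_j/N+iN^{-1-\tau}$ and $\Pi=\prod_{j\le k}N^{-1}\operatorname{Im}\operatorname{tr}G(z_j)$. Poisson smoothing at scale $N^{-\tau}$ in each variable changes $\mathcal O(\boldsymbol\alpha)$ by at most $CN^{-\tau}\prod_j(1+\alpha_j^2)^{-1}$. By (6.4) at $\eta=1/N$,
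$$\sum_{i_1,\dots,i_k}\mathcal O\big(N(\lambda_{i_1}-E),\dots,N(\lambda_{i_k}-E)\big)-\pi^{-k}\int\mathcal O\,\Pi\,d\boldsymbol\alpha\prec N^{-\tau}.$$
Sums over distinct indices are linear combinations of such sums in at most $k$ variables. It therefore suffices to show that $\mathbb E\Pi(H^{\zeta_*})-\mathbb E\Pi(H)\to0$, uniformly in bounded $\boldsymbol\alpha$.

*Step 3: comparison.* Put $f^a=e_a-L^{-1}\mathbf 1$ and $\Xi_a=\Xi(f^a)$. Note that $S-\mathbf 1\mathbf 1^{\mathsf T}/L=\sum_{a,b}S_{ab}f^a(f^b)^{\mathsf T}$. Gaussian integration by parts writes $\partial_\zeta\mathbb E\Pi$ as a linear combination of boundedly many expectations. Each contains at most $k$ of the factors of $\Pi$, which are $\prec N^\tau$, multiplied by one of
$$\frac1{NW}\sum_{a,b}S_{ab}\operatorname{tr}(f^aG_1^2)\operatorname{tr}(f^bG_1),\qquad\frac1{N^2W}\sum_{a,b}S_{ab}\operatorname{tr}(f^aG_1^2f^bG_2^2).$$
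Here $G_1,G_2$ are resolvents at some of the points $z_j,\bar z_j$.

For real $\lambda$ we have $|\lambda-z_\circ|\le C\eta_\circ N^{1+\tau}|\lambda-z_j|$. The spectral decomposition and Cauchy–Schwarz then give
$$|\operatorname{tr}(f^aG_1^2f^bG_2^2)|\le CN^{4+4\tau}L^{-2}\,\Xi_a\Xi_b.$$
By (6.4), $\operatorname{tr}(f^bG_1)\prec WN^\tau$. In $\operatorname{tr}(f^aG_1^2)$, the eigenvalues with $|\lambda_i-E|\le\eta_\circ$ satisfy $|\langle\psi_i,f^a\psi_i\rangle|\le2\Xi_a/L$, and the others satisfy $|\lambda_i-z_j|\ge c|\lambda_i-z_\circ|$. By Ward's identity and (6.4),
$$|\operatorname{tr}(f^aG_1^2)|\le\frac{2\Xi_a}L\|G_1\|_2^2+C\max_c\|G(z_\circ)P_c\|_2^2\prec\frac{N^{2+2\tau}}L\Big(\Xi_a+\frac1{N\eta_\circ}\Big).$$
Theorem 2.3 now yields $\zeta_*|\partial_\zeta\mathbb E\Pi|\prec N^{(k+5)\tau-\mathfrak c/3}$. Choosing $\tau<\mathfrak c/(3k+15)$ and integrating in $\zeta$ finishes the proof. ∎
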